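\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemma}[te]{Lemma}
\newtheorem{pb}[te]{Problem}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wt}{wt}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}

\title[Elementary extensions of Coxeter groups]{Elementary extensions of Coxeter groups and the Tarski problem for right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a subgroup of a Coxeter group. We prove that $G$ is an elementary subgroup of $\langle G,t\mid [t,C]=1\rangle$ whenever $C$ is the virtual centralizer of a subgroup that is not virtually abelian and has irreducible parabolic closure. The group $C$ may be infinite and need not be normal. We deduce the classification of right-angled Artin groups up to elementary equivalence. We also prove that the two non-isomorphic $\forall\exists$-equivalent Coxeter groups of Andr\'e and Paolini are elementarily equivalent, and we construct one-ended irreducible Coxeter groups that are elementarily equivalent but not isomorphic. The proof uses neither quantifier elimination nor the solution of Tarski's problem for free groups.
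\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Coxeter system $(W,S)$ is a group $W$ with a finite generating set $S$ of involutions, the only further relations being those that prescribe the orders of the products $ss'$. For $L\subseteq S$ we write $W_L$ for the subgroup generated by $L$, and $L^\perp$ for the set of generators outside $L$ that commute with all of $L$. The conjugates of the groups $W_L$ are the \emph{parabolic} subgroups, and $\Pc(N)$ denotes the smallest one containing $N$. The right-angled Artin group $A_\Gamma$ of a finite graph $\Gamma$ is generated by the vertices, adjacent vertices commuting; we use the notation $A_L$ and $L^\perp$ for it as well.

Andr\'e and Paolini \cite{AP} study how much of a Coxeter group is remembered by its first-order theory. Besides several rigidity theorems, they construct two non-isomorphic Coxeter groups satisfying the same $\forall\exists$-sentences, and they expect these groups to be elementarily equivalent. The situation for right-angled Artin groups is similar. Casals-Ruiz, Kazachkov and de la Nuez Gonz\'alez \cite{CKN} show that the theory of $A_\Gamma$ determines a graph that they call the core of $\Gamma$. They conjecture the converse, and prove it for the groups built from $\mathbb Z$ by free products and direct products with $\mathbb Z$.

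What is missing in both cases is a way of proving that two groups \emph{are} elementarily equivalent. This is known for free groups \cite{KM,Sel6}, and Sela has treated torsion-free hyperbolic groups \cite{Sel7} and free products \cite{Sel10}. For HNN extensions over finite subgroups, Andr\'e \cite{And} and Andr\'e--Fruchter \cite{AF} handle $\exists\forall\exists$-formulas. But Coxeter groups and right-angled Artin groups typically split over infinite subgroups, and not acylindrically. Our main result concerns such splittings. For $C\leq G$, put
\[G[C]=\langle G,t\mid tc=ct\text{ for all }c\in C\rangle.\]
Let $G$ be a subgroup of a Coxeter group. Let $N\leq G$ be a subgroup that is not virtually abelian, such that $\Pc(N)$ has exactly one infinite irreducible component. The elements of $G$ that centralize some finite-index subgroup of $N$ form a subgroup, and we call the subgroups obtained in this way \emph{admissible} in $G$.

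\begin{te}\label{main}
Let $G$ be a subgroup of a Coxeter group and let $C$ be admissible in $G$. Then $G$ is an elementary subgroup of $G[C]$.
\end{te}

For example, $W\prec W[W_{L^\perp}]$ whenever $W_L$ is irreducible, infinite and not affine. Since $W[C]$ has infinite abelianization, a first-order rigid Coxeter group must be virtually abelian; for the converse see \cite{PS} and \cite[Section 10]{AP}.

We first apply Theorem \ref{main} to right-angled Artin groups. A non-empty set of vertices is \emph{irreducible} if the subgraph it spans is not a join. A vertex $v$ is \emph{redundant} if $\lk(v)=L^\perp$ for some irreducible set $L$ with $|L|\geq2$ and $v\notin L$. Deleting redundant vertices one at a time, until none is left, produces a \emph{reduction} of $\Gamma$.

\begin{te}\label{raag}
Two right-angled Artin groups $A_\Gamma$ and $A_\Delta$ are elementarily equivalent if and only if $\Gamma$ and $\Delta$ have isomorphic reductions. In particular, the reduction is unique up to isomorphism.
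\end{te}

Thus an edgeless graph with at least two vertices reduces to two points. A tree is reduced by repeatedly deleting a leaf whose neighbour has valence at least three. Theorem \ref{raag} solves the classification problem raised in \cite{CKN}, by an invariant of the kind predicted there. We prove both implications directly, and do not use or compare with the definition of the core.

For Coxeter groups, Theorem \ref{main} shows that the theory does not always see how an amalgam is glued.

\begin{te}\label{reglue}
Let $W=A\ast_CB$, let $\alpha\in\mathrm{Aut}(C)$, and let $W'$ be the amalgam in which $c\in B$ is identified with $\alpha(c)\in A$. Suppose that $W$ and $W'$ are Coxeter groups in which $C\leq A$ is admissible, and that $\alpha$ is induced by a conjugation in $W$ and by a conjugation in $W'$. Then $W\equiv W'$.
\end{te}

\begin{co}\label{examples}
The two non-isomorphic Coxeter groups of \cite[Theorem 1.7]{AP} are elementarily equivalent. Moreover, there are one-ended irreducible Coxeter groups that are elementarily equivalent but not isomorphic.
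\end{co}

By \cite[Theorem 1.8]{AP}, the second phenomenon cannot occur for hyperbolic groups. We do not obtain a classification of all Coxeter groups.

\begin{pb}
Find a list of moves, including those of Theorem \ref{reglue}, that generates elementary equivalence among Coxeter groups.
\end{pb}

Theorem \ref{main} is a case of a statement about the projection systems of Bestvina, Bromberg and Fujiwara \cite{BBF}. The terms are defined in Section \ref{lines}.

\begin{te}\label{general}
Let $G$ be a group with a system of lines, and let $C$ be the pointwise stabilizer of a set of at least two lines. Then $G\prec G[C]$.
\end{te}

The translates of an axis in a non-abelian free group form a system of lines, so the argument includes a proof of the theorem of \cite{KM,Sel6} that $F_2\prec F_3$. The idea is to simulate $t$ by a long word of $G$, and to show that inserting new letters in the middle of such words does not affect any formula. There are three ingredients.
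\begin{enumerate}[(A)]
\item Words for the elements of $G$ that form exact tripods up to two letters on each side. They come from \cite{BBFS}. Marking occurrences of long subwords goes back to Merzlyakov's formal solutions and to Brooks' quasimorphisms.
\item An equivariant form of Stallings folding \cite{Sta}, with an Euler characteristic adapted to infinite stabilizers. Similar weights were used by Hill \cite{Hil} to prove accessibility.
\item A uniform version of Takahasi's theorem on algebraic extensions (see \cite{MVW}), namely Lemma \ref{split}. It plays the role of Sela's bound on the number of rigid solutions \cite{Sel3}, and rests on a periodicity argument in the style of Fine and Wilf.
\end{enumerate}

\medskip\noindent
\textbf{Notation:} $G_x$ is the stabilizer of $x$, and $F(\Omega)$ is the free group on $\Omega$. Elements of $F(\Omega)\rtimes G$ are written $(w,g)$. The symbols $\equiv$ and $\prec$ denote elementary equivalence and elementary inclusion.

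\section{Systems of lines}\label{lines}

\begin{de}
A \emph{system of lines} for $G$ is a set $\mathbf Y$ of copies of $\mathbb R$, permuted transitively and isometrically by $G$, together with equivariant non-empty subsets $\pi_Y(X)\subseteq Y$ for $X\neq Y$, satisfying the conditions below for some $\theta>0$. Here $d_Y(X,Z)$ is the diameter of $\pi_Y(X)\cup\pi_Y(Z)$, and a \emph{fixator} is the pointwise stabilizer of a set of at least two lines.
\begin{enumerate}
\item[(P0)] $d_Y(X,X)\leq\theta$.
\item[(P1)] If $d_Y(X,Z)>\theta$, then $d_X(Y,Z)\leq\theta$.
\item[(P2)] Given $X$ and $Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\item[(P3)] Each line is translated non-trivially by an element that centralizes its pointwise stabilizer.
\item[(P4)] Chains of fixators have bounded length.
\end{enumerate}
\end{de}

Fix such a system until the end of Section \ref{proofgeneral}. Let $\cP$ consist of $G$ and the fixators. This family is closed under conjugation and intersection.

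\subsection{Passages}
By \cite[Theorem 4.1 and its proof]{BBFS}, after moving the projections equivariantly by a bounded amount and increasing $\theta$, we may assume that
\begin{equation}\label{strict}
d_Y(X,Z)>\theta\quad\Longrightarrow\quad\pi_Z(X)=\pi_Z(Y).
\end{equation}
A \emph{passage} of $(X,Z)$ is a triple $(U,\pi_U(X),\pi_U(Z))$ with $d_U(X,Z)>2\theta$. Its inverse is obtained by exchanging the last two entries. The following facts are \cite[Lemma 2.2, Proposition 2.3, Lemma 2.4]{BBFS}, read with \eqref{strict}.
\begin{enumerate}[(a)]
\item The passages of $(X,Z)$ are linearly ordered. If $U<U'$ are the lines of two of them, then $\pi_U(U')=\pi_U(Z)$ and $\pi_{U'}(U)=\pi_{U'}(X)$.
\item If $d_{U_i}(U_{i-1},U_{i+1})>2\theta$ for $0<i<n$, then the passages of $(U_{i-1},U_{i+1})$ through $U_i$ are passages of $(U_0,U_n)$, in this order.
\end{enumerate}
Hence the passages of $(X,Z)$ between $U$ and $U'$ are exactly the passages of $(U,U')$. This remains true for $U=X$ or $U'=Z$.

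\subsection{Markers}\label{markers}
Fix a fixator $P$. By (P4) it is the fixator of finitely many distinct lines $\ell_1,\dots,\ell_r$ with $r\geq2$. Extend this list periodically and put $o=\ell_0$. Let $\gamma_j$ translate $\ell_j$ as in (P3). Define
\[m_0=1,\qquad m_j=m_{j-1}\gamma_j^{n_j},\qquad U_j=m_j\ell_j.\]
We have $d_{U_j}(U_{j-1},U_{j+1})=d_{\ell_j}(\ell_{j-1},\gamma_j^{n_j}\ell_{j+1})$. Choose the $n_j$ so that these numbers increase strictly and exceed $3\theta$ and all the numbers $d_U(\ell_i,\ell_{i+1})$. Let $\mu_j$ be the passage of $(U_{j-1},U_{j+1})$ through $U_j$. A \emph{marker} is a passage $g\mu_j^{\pm1}$, and $j$ is its \emph{index}.

The elements $m_j$ centralize $P$, so $P$ fixes every $\mu_j$. Conversely, an element fixing $\mu_j$ fixes $U_j$ pointwise. Since each $\gamma_j$ centralizes the pointwise stabilizer of $\ell_j$, it follows that \emph{the stabilizer of any $r$ consecutive markers $\mu_j$ is $P$}.

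\subsection{Legal words}
Let $\Omega$ be a $G$-set whose stabilizers are fixators, with $|G|+\aleph_0$ orbits for each conjugacy class of fixators. Its elements and their inverses are the \emph{base letters}. Put
\[H=F(\Omega)\rtimes G.\]
This is a multiple HNN extension of $G$, with one stable letter for each orbit. If $\Omega_0\subseteq\Omega$ is an orbit of type $G/C$, then $F(\Omega_0)\rtimes G=G[C]$.

Attach equivariantly to each $x\in\Omega$ two lines $\iota x$ and $\tau x$. We arrange that, for every fixator $Q$ and all lines $U,U'$ preserved by $Q$, infinitely many orbits contain a letter with stabilizer $Q$ and lines $(U,U')$. Put $\iota x^{-1}=\tau x$ and $\tau x^{-1}=\iota x$. For a marker $x$, let $\iota x=\tau x$ be its line.

Let $x_1\cdots x_n$ be a word in base letters and markers, and put $\tau x_0=X$ and $\iota x_{n+1}=Z$. The word is \emph{legal from $X$ to $Z$} if, whenever the terms make sense,
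\begin{enumerate}[(L1)]
\item $x_{i+1}\neq x_i^{-1}$;
\item no marker is a passage of $(\tau x_i,\iota x_{i+1})$;
\item if $x_i$ is a marker, then it is a passage of $(\tau x_{i-1},\iota x_{i+1})$.
\end{enumerate}
All of these are conditions on pairs of consecutive letters.

\begin{lemma}\label{legal}
The base letters of a legal word form a reduced word. For each $w\in F(\Omega)$ there is a unique legal word $\omega(X,w,Z)$ from $X$ to $Z$ whose base letters spell $w$. Moreover, we can write
\[\omega(Y,w,X)=\alpha_0\epsilon_1\alpha_1,\quad \omega(Y,w',Z)=\alpha_0\epsilon_2\alpha_2,\quad \omega(X,w^{-1}w',Z)=\alpha_1^{-1}\epsilon_3\alpha_2,\]
where $\alpha_0$ is the longest common prefix of the first two words and each $\epsilon_i$ consists of at most two markers.
\end{lemma}

\begin{proof}
By (a) and (b), the only legal word from $X$ to $Z$ without base letters is the ordered list of the markers that are passages of $(X,Z)$. It is empty if $X=Z$. The first two assertions follow.

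For the last one, remove the three legs of the tripod formed by $w$ and $w'$ in $F(\Omega)$. This reduces us to $w=w'=1$, where we follow \cite[Lemma 3.6]{BBFS}. The passages common to $(X,Z)$ and $(X,Y)$ form an initial segment of both lists. Let $U$ be the line of a passage of $(X,Z)$, and suppose that $U=Y$ or $d_U(X,Y)>\theta$. For $U'<U$, (a) and \eqref{strict} give $\pi_{U'}(Y)=\pi_{U'}(Z)$, so all earlier passages are shared with $(X,Y)$. If $U$ is not of this kind, then $d_U(Y,Z)>\theta$, and all later passages are shared with $(Y,Z)$. So at most two passages of $(X,Z)$ are not shared. The other two sides are treated in the same way.
\end{proof}

We call the $\alpha_i$ the \emph{legs} of the tripod. For $h=(w,g)\in H$ put $\omega(h)=\omega(o,w,go)$. If $r$ divides $n+1$, then $\omega(m_n)=\mu_1\cdots\mu_n$.

\section{Folding equivariant graphs}\label{folding}

Let $\cA=\Omega\sqcup(G/P\times\mathbb N)$. Until the end of Section \ref{proofgeneral}, a \emph{graph} is a connected graph with the following structure. The group $G$ acts without inversions, with finitely many orbits of edges, and fixes a base vertex. Vertex stabilizers lie in $\cP$ and edge stabilizers are fixators. Oriented edges are labelled equivariantly by elements of $F(\cA)$.

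Vertices are always identified equivariantly, and we then make the further identifications needed to replace the new stabilizer by the smallest member of $\cP$ containing it. We write $\Gamma\vee\Gamma'$ for two graphs glued at their base vertices. A \emph{loop} is a closed path at the base vertex, and the labels of loops form the \emph{group} of the graph.

A graph is \emph{folded} if its labels lie in $\cA^{\pm1}$ and the edges leaving each vertex have distinct labels. As in \cite{Sta}, the \emph{core} of a folded graph (the union of its reduced loops) depends only on its group, and it immerses in every folded graph with a larger group.

Given loops $\beta_i$ and elements $g_i\in G$, relabel the edges by an equivariant injection into $\Omega$. This gives a tuple of elements of $H$, the \emph{generic tuple} of $(\beta_i,g_i)_i$. It is well defined up to an automorphism of $H$, and it depends only on the edges that are used.

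For $Q\in\cP$ let $\wt(Q)=2^k$, where $k$ is the greatest length of a chain in $\cP$ from $Q$ up to $G$. Summing over orbits of edges and of vertices, put
\[\delta(\Gamma)=\sum_e\wt(G_e)-\sum_x\wt(G_x).\]
A folded graph and its core have the same $\delta$.

The group $\Pi=\pi_1(\Gamma)\rtimes G$ acts on the universal cover $\widetilde\Gamma$ and, through the labels, on the Cayley tree $T$ of $F(\cA)$. We call $\Gamma$ \emph{faithful} if every subgroup of $\Pi$ fixing a vertex of $T$ fixes a vertex of $\widetilde\Gamma$. A subgroup that fixes a vertex of a tree fixes a vertex of every invariant subtree. Hence folded graphs are faithful, and \emph{a graph with a label-preserving immersion into a faithful graph is faithful}.

The following operations on orbits of edges are the \emph{neutral moves}:
\begin{itemize}
\item subdividing an edge;
\item attaching an edge with a new endpoint that has the same stabilizer as the edge;
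\item sliding an end of an edge $e$ along a path that is fixed by $G_e$ and avoids the orbit of $e$, the labels being multiplied;
\item collapsing an edge $e$ with trivial label, if its endpoints lie in distinct orbits and one of them has stabilizer $G_e$.
\end{itemize}
They preserve $\delta$, the group $\Pi$ with its action on $T$, and the family of subgroups fixing a vertex of $\widetilde\Gamma$. They change generic tuples by automorphisms of $H$ which multiply some letters by words in the others. For the last move, one multiplies the other letters at that endpoint by the letter of $e$.

A vertex is \emph{regular} if it has valence two and its stabilizer fixes both edges.

\begin{lemma}\label{fold}
Every graph $\Gamma$ has a \emph{folding}: a folded graph $\bar\Gamma$ whose group is the smallest group of a folded graph containing the group of $\Gamma$. Moreover:
\begin{enumerate}[(1)]
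\item $\delta(\bar\Gamma)\leq\delta(\Gamma)$. Equality holds if and only if $\Gamma$ is faithful, and in that case $\bar\Gamma$ is obtained from $\Gamma$ by neutral moves.
\item The number of orbits of non-regular vertices of $\bar\Gamma$, and of edges adjacent to them, is bounded in terms of the number of orbits of edges of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subdivide so that labels have length at most one, and collapse the edges with trivial label. Suppose that two edges leaving $x$ have the same label $a$. Put $Q=G_x\cap G_a$. Let $e_0$ be an edge leaving $x$ with label $a$ and stabilizer $Q$; if there is none, attach one. Take another edge $e$ leaving $x$ with label $a$. It is not in the orbit of $e_0$. Slide it along $e_0$, which makes its label trivial, and collapse it. The sum $\sum_e\wt(G_e)$ decreases, so the process ends with a folded graph. All these identifications hold in the Schreier graph of any larger group coming from a folded graph, which proves minimality.

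(1) Consider a collapse that is not neutral, of an edge $e$ with endpoints $x,y$. If $x,y$ are in distinct orbits, then $\wt(G_x)+\wt(G_y)\leq\wt(G_e)$, because $G_e$ is proper in both. If they are in the same orbit, then $\wt(G_x)\leq\wt(G_e)$. In both cases $\delta$ drops strictly.

Moreover, the graph was not faithful before this collapse. Indeed, the two ends of a lift of $e$ have the same image in $T$. In the first case their stabilizers have no common fixed vertex in $\widetilde\Gamma$. In the second case an element taking one end to the other has no fixed vertex. Since folded graphs are faithful, (1) follows.

(2) Choose a spanning tree of $G\backslash\bar\Gamma$, and let $e_x$ be the first edge from a vertex $x$ towards the base vertex. Then
\[\delta(\bar\Gamma)+1=\sum_x\bigl(\wt(G_{e_x})-\wt(G_x)\bigr)+\sum_{e\text{ outside the tree}}\wt(G_e).\]
All terms are non-negative integers. So there are boundedly many edges outside the tree, and boundedly many vertices with $G_{e_x}\neq G_x$. A vertex of valence one in $\bar\Gamma$ comes from a vertex of $\Gamma$. Hence the tree has boundedly many leaves and branch points. Along each remaining segment, the stabilizers decrease as we move away from the base vertex. They decrease strictly boundedly often, and all other vertices are regular.
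\end{proof}

\section{Patterns}

We now use nonstandard analysis. We work in an $\aleph_1$-saturated ultrapower of a universe containing the objects above. We keep their names, except that we write $H^*$ for the extension of $H$. Words, graphs and maps are internal, and Sections \ref{lines} and \ref{folding} apply to them by transfer. \emph{Finite} always means finite in the standard sense. Tuples of elements of $H^*$ have finite length.

\subsection{Levels}
A \emph{level} is a pair $\Lambda=(R,K)$, where $R\geq r$ is finite and $K$ is a finite set of possibly infinite indices. A level is \emph{coarser} than another if both entries are at least as large. A \emph{window} of a legal word is a factor $g(\mu_{j-R}\cdots\mu_{j+R})^{\pm1}$ with no index in $K$. Its middle letter is \emph{active}, and has \emph{label} $(gP,j)^{\pm1}$; this is well defined by Subsection \ref{markers}. Base letters are always active and are their own labels. We write $\omega_\Lambda$ for the word of labels of the active letters of $\omega$.

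A label determines its letter. So the uniqueness in Lemma \ref{legal} gives:
\begin{equation}\label{determined}
\parbox{0.85\textwidth}{a factor that begins and ends with active letters is determined by the labels of the active letters that it contains.}
\end{equation}
The same holds for a prefix ending with an active letter, once the initial line is given. Also, $\omega_\Lambda$ is reduced, since a legal word without base letters from a line to itself is empty.

If every window of the three words in Lemma \ref{legal} lies in a leg, then the three words $\omega_\Lambda$ form an exact tripod. For given words this holds as soon as $K$ contains the indices of the letters in or next to the $\epsilon_i$. Therefore:
\begin{equation}\label{mult}
\parbox{0.85\textwidth}{the map $h=(w,g)\mapsto(\omega_\Lambda(h),g)$ respects any given product in $H^*$, if $\Lambda$ is coarse enough.}
\end{equation}

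\subsection{Patterns}
Folded graphs will carry an invariant set of \emph{distinguished} vertices containing the non-regular ones. These cut the graph into \emph{arcs}. The edges of an arc have the same stabilizer and lie in distinct orbits. The graph has \emph{finite type} if it has finitely many orbits of arcs. The first and last letters of arcs are its \emph{end letters}. When we fold, we distinguish the images of distinguished vertices. By Lemma \ref{fold}, finite type is preserved by wedges, finitely many identifications and folding.

\begin{de}
A \emph{pattern} of level $\Lambda$ for a tuple $v=(v_k)$ in $H^*$ is a folded graph $X$ of finite type in which each $\omega_\Lambda(v_k)$ labels a loop, and which is covered by the translates of these loops.
\end{de}

Each active letter of $\omega(v_k)$ is thus \emph{carried} by an edge of $X$. Each arc is read along an interval of a translate of some $\omega(v_k)$. Patterns exist at every level: fold a wedge of loops.

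We write $X\leq Y$ if the level of $Y$ is coarser than that of $X$ and there is an equivariant map $X\to Y$ with the following properties. It sends distinguished vertices to distinguished vertices. It sends the edge carrying a letter to the edge of $Y$ carrying it if the letter is still active, and to a vertex otherwise.

\begin{lemma}\label{transport}
Let $X$ be a pattern. Let $\Lambda=(R,K)$ be coarser than its level, with $K$ containing the indices of its end letters. Then whether a letter is active at $\Lambda$ depends only on the edge of $X$ carrying it. Erasing the inactive labels and folding gives a pattern $X^\Lambda\geq X$. Any two patterns for $v$ have an upper bound.
\end{lemma}

\begin{proof}
A window of level $\Lambda$ contains no end letter. So it lies in the interval of the arc carrying its middle letter, and this interval is determined by the arc, by \eqref{determined}. For the last assertion, fold $X^\Lambda\vee Y^\Lambda$.
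\end{proof}

The label of a path of $X$ after erasing the inactive letters is its \emph{$\Lambda$-label}.

\subsection{Decorations}
Replace some letters of the words $\omega(v_k)$ by base letters with the same lines $\iota,\tau$, called \emph{copies}. We require that the copies come from orbits not occurring in $v$, and that the \emph{original} letter be an equivariant function of its copy. The new words are legal. They are the words $\omega(v'_k)$ of a tuple $v'$ with the same components in $G$, which we call a \emph{decoration} of $v$.

A decoration is \emph{compatible} with a pattern $X$ if only active letters are replaced, and if the replacement is prescribed by an equivariant relabelling of edges of $X$. It is then compatible with every smaller pattern. We say that $X$ \emph{decides} a formula $\varphi$ at $v$ if $\varphi(v')\Leftrightarrow\varphi(v)$ in $H^*$ for all decorations $v'$ compatible with $X$.

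\begin{lemma}\label{generic}
Suppose that $X$ decides $\varphi$ at $v$. Let $B$ be a folded graph of finite type whose group contains that of $X^\Lambda$. Then $\varphi$ has the same truth value at $v$ and at the generic tuple of the loops of $B$ labelled $\omega_\Lambda(v_k)$.
\end{lemma}

\begin{proof}
The part of $B$ covered by these loops is a pattern $Y\geq X$. In each orbit of arcs of $Y$, replace one edge by a copy $s$ having the stabilizer of the arc, using distinct orbits of copies. This decoration is compatible with $X$. The base letters of the arc now spell $\alpha s\alpha'$, where $\alpha,\alpha'$ are fixed by $G_s$ and contain no copies. The automorphism $s\mapsto\alpha^{-1}s\alpha'^{-1}$ takes the decoration to the generic tuple.
\end{proof}

\section{A key proposition}

\begin{prop}\label{key}
For every formula $\varphi$ and every tuple $v$ in $H^*$, some pattern decides $\varphi$ at $v$.
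\end{prop}

The proof occupies this section. We treat multiplication as a ternary relation and argue by induction on the formula. Boolean combinations are handled by taking upper bounds of patterns.

If an atomic formula holds at $v$, then by \eqref{mult} it holds for the loops in any pattern of coarse enough level. It therefore holds for every compatible decoration. Conversely, an endomorphism of $H^*$ takes any decoration back to $v$: send each copy to its original if this is a base letter, and to $1$ otherwise. So inequations are preserved as well.

Let $\psi(x)=\exists y\,\varphi(x,y)$, where the proposition is known for $\varphi$. Suppose first that $\varphi(v,c)$ holds. Take a pattern deciding $\varphi$ at $(v,c)$, and let $X$ be the part covered by $v$. Given a decoration $v'$ compatible with $X$, we may rename its copies so that their orbits do not occur in $c$. The same relabelling of edges gives a decoration $(v',c')$, which satisfies $\varphi$. So $X$ decides $\psi$.

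Suppose from now on that $\psi(v)$ is false and that no pattern decides $\psi$ at $v$. Let $\M$ be a countable elementary submodel of the nonstandard universe containing $v$ and the data of Section \ref{lines}. The patterns for $v$ that belong to $\M$ form a countable directed set, and each has a compatible decoration satisfying $\psi$. By saturation, there is a decoration $v'$ that \emph{satisfies $\psi$ and is compatible with every pattern in $\M$}. We will reach a contradiction by constructing $b$ such that $\varphi(v,b)$ holds.

\subsection{Two labellings of the same graph}
The indices of the end letters of a pattern in $\M$ belong to $\M$. The index of a replaced marker does not, since that marker is active at every level in $\M$. The indices in a window are either all in $\M$ or all outside it. Hence:
\begin{equation}\label{far}
\parbox{0.85\textwidth}{no window contains both a replaced marker and an end letter of a pattern in $\M$.}
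\end{equation}
For a level $\Lambda=(R,K)$ we put $\Lambda_0=(R,K\cap\M)$, which belongs to $\M$.

\begin{lemma}\label{two}
Let $Y\in\M$ be a pattern of level $\Lambda_0$. Relabelling edges as prescribed by the decoration, and collapsing some edges in the interiors of arcs, gives a pattern $Y'$ for $v'$ of level $\Lambda$. It has the same distinguished vertices and arcs as $Y$.
\end{lemma}

\begin{proof}
A letter that is $\Lambda$-active for $v'$ comes from a letter that is $\Lambda_0$-active for $v$. Conversely, consider a marker that is $\Lambda_0$-active for $v$. If its index is in $\M$, then its window avoids $K$ and the replaced markers, so it stays active. In particular the end letters stay active. Otherwise its window lies in the interval of an arc, so whether it stays active depends only on the edge carrying it.

Collapse the edges that do not stay active. The result is folded at the distinguished vertices, because distinct letters have distinct copies. It is folded at the other vertices because the words $\omega_\Lambda(v'_k)$ are reduced.
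\end{proof}

The lemma also applies to the trivial decoration, and gives a pattern $Y^\circ$ for $v$ of level $\Lambda$. Thus $Y$, $Y'$ and $Y^\circ$ are labelled subdivisions of one graph.

\subsection{Long overlaps}

\begin{lemma}\label{overlap}
Let $Y\in\M$ be a pattern, let $\Sigma$ be an invariant union of its arcs, and let $n\geq0$. Suppose that in some pattern $Y_0\geq Y$ of the same level, the image of $\Sigma$ has at most $k(n+1)$ orbits of edges, with $k$ finite. Then there is a pattern $Y_1\geq Y$ in $\M$, of the same level, in which any two reduced paths of $\Sigma$ of length $n$ with the same label have the same image.
\end{lemma}

The point is that $Y_0$ and $n$ need not belong to $\M$.

\begin{proof}
Among the patterns above $Y$ of the same level with no more orbits of arcs than $Y_0$, take one minimizing the number of orbits of edges in the image of $\Sigma$. It can be chosen in $\M$. Replace $Y$ by it and $\Sigma$ by its image, and decrease $n$ as far as the inequality allows. Now $n\in\M$, and the arcs of $\Sigma$ have length at most a finite multiple of $n+1$.

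To \emph{pin} a vertex is to identify it with the base vertex. Under the length hypothesis just obtained, we show that it suffices to pin finitely many vertices and fold. By elementarity, these can then be chosen in $\M$. Note that two paths with the same label coincide in a folded graph as soon as they agree at one vertex.

We use induction on the number of orbits of arcs in $\Sigma$. Let $e$ be a longest arc and $\Sigma'$ the union of the other orbits. We may assume $n\leq|e|$. If $n$ is finite, pin all the vertices of $\Sigma$. Otherwise, cut $e$ into finitely many pieces of length between $n/40$ and $n/20$.

A reduced path of length $n$ in $\Sigma$ consists of at most three segments, each lying in $\Sigma'$ or in a translate of $e$. Given two such paths, there is a subinterval of length at least $n/5$ on which each of them is of one of these two kinds. If both lie in $\Sigma'$ there, induction applies. So it suffices, for each piece $I$, to identify with $I$ every path having its label and lying in $\Sigma'$ or in a translate of $e$.

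If there is such a path in $\Sigma'$, pin the origins of one of them and of $I$, and apply induction to the others.

For the remaining paths, pin the midpoint of $I$. We must arrange that the midpoints of all subpaths of $e^{\pm1}$ labelled by a translate of the label of $I$ go to the base vertex. Fix an orientation of $e$, with vertices $x_t$ and labels $a_t$, and put $l=|I|$. Group these subpaths into finitely many classes, in each of which the starting positions differ by at most $l/10$. Fix a class and a starting position $i$ in it. For every other starting position $i+q$ in the class there is $g_q\in G$ such that
\[g_qa_t=a_{t+q}\qquad(i\leq t<i+l).\]
Let $u$ be the midpoint of the subpath starting at $i$. If the class has one element, pin $x_u$. Otherwise let $q_0$ be the greatest common divisor of the numbers $q$. Write $q_0$ as a sum of terms $\pm q$, ordered so that all partial sums have absolute value at most $l/10$. The corresponding product $g$ of elements $g_q^{\pm1}$ satisfies $ga_t=a_{t+q_0}$ for $i+l/5\leq t\leq i+4l/5$.

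Pin $x_u$ and $x_{u+q_0}$. Since $g$ fixes the base vertex, after folding we have $gx_t=x_{t+q_0}$ throughout this range. So $x_{u+q}$ goes to the base vertex for every $q$, as required.
\end{proof}

\subsection{Splitting off the part that depends on $v$}

\begin{lemma}\label{split}
Let $Y\in\M$ be a pattern of level $\Lambda_0$. Let $B$ be a folded graph of finite type, with a label-preserving map $Y'\to B$ sending distinguished vertices to distinguished vertices. Then there are a pattern $\widehat Y\geq Y$ in $\M$ of level $\Lambda_0$, arcs $f_1,\dots,f_p$ of $B$, and concatenations of arcs $\vartheta_1,\dots,\vartheta_p$ in $B$, with $p$ finite, such that:
\begin{enumerate}[(1)]
\item $\vartheta_i$ is fixed by $G_{f_i}$ and crosses $f_i$ once; it crosses no other translate of $f_i$, and no translate of $f_j$ for $j<i$;
\item $\vartheta_i$ is read along an interval of a translate of some $\omega(v'_k)$, and this interval is a loop in $\widehat Y'$;
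\item each arc of $Y'$ maps to a concatenation of translates of the $\vartheta_i^{\pm1}$, and every $\vartheta_i$ occurs.
\end{enumerate}
The same holds with $v$, $Y^\circ$, $\widehat Y^\circ$ in place of $v'$, $Y'$, $\widehat Y'$.
\end{lemma}

\begin{proof}
We construct patterns $Y=Y_0\leq Y_1\leq\cdots$ in $\M$ of level $\Lambda_0$, and invariant subgraphs $\Theta_i$ of the fibre product of $Y'_i$ and $B$. These subgraphs need not be connected. We start with the graph $\Theta_0$ of the given map.

Call a vertex of the fibre product distinguished if both of its projections are. Each $\Theta_i$ will be a union of paths that join distinguished vertices and are read along intervals of translates of the $\omega(v'_k)$. Both projections are immersions, so the other vertices of $\Theta_i$ are regular. Thus $\Theta_i$ is a union of arcs read along such intervals. Every edge of $\Theta_i$ above an arc $f$ of $B$ belongs to a lift of $f$ contained in one of these arcs.

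Suppose that $\Theta_i$ has an edge. Let $\Sigma$ be the union of the arcs of $Y_i$ that it covers. Let $f$ be an arc of $B$ that it covers. By \eqref{determined}, $f$ determines the legal word from its first letter to its last. Replace the copies in this word by their originals, and let $\hat f$ be the word of labels of the $\Lambda_0$-active letters of the result. Let $J$ be the finite set of indices at distance at most $R$ from $K$, or from the index of an end letter of $B$ or of its original.

We claim that the label in $Y_i$ of an arc of $\Theta_i$ is a concatenation of words $\hat f$ and of letters with index in $J$. In the interval of a lift of $f$, a $\Lambda_0$-active letter that is missing from $\hat f$ has a window sticking out of the interval. So its index is in $J$, and it comes before or after all the letters of $\hat f$. A $\Lambda_0$-active letter between the intervals of two consecutive lifts is not $\Lambda$-active for $v'$. So its window meets $K$ or contains a replaced marker. In the latter case no active letter separates it from the nearest replaced marker, which is therefore the original of an end letter of $B$. This proves the claim.

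Attach to $Y_i$ loops labelled by the words $\hat f$ and by the letters with index in $J$, pin its distinguished vertices, and fold. By the claim, $\Sigma$ is mapped into the image of the new loops. Choose $f=f_{i+1}$ with $n=|\hat f|$ maximal. The image of $\Sigma$ has at most a finite multiple of $n+1$ orbits of edges. The part of the folded graph covered by $v$ is a pattern, so Lemma \ref{overlap} applies and provides $Y_{i+1}\in\M$.

Each lift of $f$ to $\Theta_i$ determines a path of $\Sigma$ labelled $\hat f$, at a position in $f$ that does not depend on the lift. (If $n=0$, take the origin of the first edge.) These paths agree in $Y_{i+1}$. Hence all the lifts of $f$ agree in $Y'_{i+1}$.

So $f$ has a unique lift to the image of $\Theta_i$ in the fibre product of $Y'_{i+1}$ and $B$, and this lift is fixed by $G_f$. It lies in an arc of this image, and we let $\vartheta_{i+1}$ be the projection of that arc to $B$. Delete the orbit of that arc to obtain $\Theta_{i+1}$, which no longer covers $f$.

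Since $B$ has finite type, some $\Theta_p$ has no edges. To obtain $\widehat Y$, pin the distinguished vertices of $Y_p$ and fold.
\end{proof}

We call these data a \emph{splitting of $B$ over $\widehat Y$}. The arcs outside the orbits of the $f_i$ are \emph{free}. By (1), we can slide $f_1,\dots,f_p$ in turn to replace them by $\vartheta_1,\dots,\vartheta_p$. This gives a faithful graph $B^\dagger$ with the same $\delta$, the same group and the same generic tuples as $B$. Its edges are the translates of the $\vartheta_i$ and the free arcs.

The translates of the $\vartheta_i$, with the base vertex, form a faithful subgraph $A$. Its group lies between those of $Y'$ and $\widehat Y'$. The \emph{dimension} of the splitting is $\delta(B)-\delta(A)$. It is finite, and a spanning forest growing out of $A$ shows that it is non-negative.

\subsection{Choice of a witness}
Choose $c'$ such that $\varphi(v',c')$ holds, and a pattern $X_0$ deciding $\varphi$ at $(v',c')$. Consider all patterns $B\geq X_0$ for $(v',c')$, together with a splitting given by Lemma \ref{split}. These exist: fold $X_0^\Lambda\vee Y'$ for some $Y\in\M$. Fix one of \emph{minimal dimension} $d$, and say that it is a splitting over $X\in\M$.

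Let $\beta$ be the tuple of loops of $(v',c')$, rewritten in $B^\dagger$. Let $Z$ be obtained from $B^\dagger$ by deleting the edges of $A$ and identifying the vertices of $A$ with the base vertex. Then $\delta(\Gamma\vee Z)=\delta(\Gamma)+d$ for every graph $\Gamma$.

From now on, $\Lambda$ is coarse enough for $B^\Lambda$ and $X^{\Lambda_0}$ to be defined, and $Z$ carries its $\Lambda$-labels. Let $Y\geq X$ be a pattern in $\M$ of level $\Lambda_0$. The interval of $\vartheta_i$ defines a loop in $X$, hence loops in $Y$, $Y'$ and $Y^\circ$. These are fixed by $G_{f_i}$, and the label in $Y'$ is the $\Lambda$-label of $\vartheta_i$. In this way $\beta$ becomes a tuple of loops in $Y'\vee Z$, with reduced labels $\omega_\Lambda(v',c')$.

\begin{lemma}\label{hopf}
For all such $\Lambda$ and $Y$, the graph $Y'\vee Z$ is faithful.
\end{lemma}

\begin{proof}
The folding $B_1$ of $B^\Lambda\vee Y'$ is a pattern above $X_0$. Apply Lemma \ref{split} to $Y'\to B_1$, and let $A_1$ be the resulting subgraph. By minimality, $\delta(B_1)\geq\delta(A_1)+d$.

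The group of $Y'\vee Z$ is generated by the group of $Y'$ and the $\Lambda$-labels of the loops of $B$. The group of $A_1$ lies between those of $Y'$ and $B_1$. So the folding of $A_1\vee Z$ has the same group as $B_1$. Since $\delta(A_1\vee Z)=\delta(A_1)+d$, Lemma \ref{fold} shows that $A_1\vee Z$ is faithful. As $A_1$ folds by neutral moves, $\bar A_1\vee Z$ is faithful too. Finally, $Y'\vee Z$ immerses in it.
\end{proof}

Let $Z^\circ$ be the graph $Z$ relabelled by an equivariant injection into $\Omega$, using orbits that occur in neither $v$ nor $v'$. We choose the letter $z$ of a free arc so that $\iota z$ is the line $\iota$ of its first letter and $\tau z$ is the line $\tau$ of its last letter, at the level of $B$.

Read $\beta$ in $X\vee Z^\circ$, keep only the base letters, and keep the components in $G$ of $(v',c')$. By Lemma \ref{split}(3), the result has the form $(v,b)$. This defines $b$. Reading $\beta$ with the decorated labels of $X$ instead gives a tuple $(v',b')$.

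\subsection{The legal words of the witness}
Rewriting $\beta$ in $B^\dagger$ involves cancellations, which could create new windows. The next lemma shows that this does not happen at coarse levels.

\begin{lemma}\label{tame}
If $\Lambda$ is coarse enough and $Y=X^{\Lambda_0}$, then the reduced labels of $\beta$ in $Y^\circ\vee Z^\circ$ are the words $\omega_\Lambda(v,b)$.
\end{lemma}

\begin{proof}
\emph{Step 1: bounded concatenations.} An \emph{anchor} is a distinguished vertex of the universal cover $\widetilde B$, together with a line. Each arc has two anchors: its origin with the line $\iota$ of its first letter, and its terminus with the line $\tau$ of its last letter. Each lift of a translate of a loop of $(v',c')$ also has two anchors: its ends, with the initial and final lines of the corresponding legal word. Two anchors are \emph{linked} if they belong to one such lift or to arcs on it.

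Two anchors $x,y$ determine a legal word $\omega(x,y)$ between their lines, whose base letters are obtained by reducing those on the path from $x$ to $y$. Call the pair \emph{exact} at $\Lambda$ if $\omega_\Lambda(x,y)$ is the reduced $\Lambda$-label of this path. We claim that, for each finite $n$, all pairs joined by a chain of at most $n$ links are exact at all sufficiently coarse levels.

For $n=1$, the word $\omega(x,y)$ is obtained by cutting the legal word of the lift at end letters of $B$. No window contains an end letter, so the pair is exact.

Suppose that the claim holds for $n$ at all levels coarser than $\Lambda_1=(R_1,K_1)$. Let $\Lambda=(R,K)$ be coarser than $\Lambda_1$, with $R\geq2R_1+1$. Assume also that $K$ contains the indices of all edges of $B^{\Lambda_1}$ within distance $2R_1+3$ of a distinguished vertex; these form a finite set. Let $(y,x)$ and $(y,z)$ be pairs joined by at most $n$ links. It suffices to show that every window of level $\Lambda$ in their tripod lies in a leg.

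If not, some window contains the $R$ letters of some leg that are closest to the centre. The $(R_1+1)$-th of these, say $a$, is $\Lambda_1$-active in $\omega(y,x)$ or in $\omega(y,z)$. By exactness, $\omega_{\Lambda_1}(y,x)$ and $\omega_{\Lambda_1}(y,z)$ label reduced paths of $B^{\Lambda_1}$ with a common origin. These paths separate, or one of them stops, at a distinguished vertex. Their common part contains all active letters of the leg $\alpha_0$ that are not among its last $R_1$ letters. By \eqref{determined} and the maximality of $\alpha_0$, it contains no letter beyond $\alpha_0$. So $a$ is within distance $2R_1+3$ of a distinguished vertex, and its index is in $K$. This is a contradiction.

\smallskip\noindent
\emph{Step 2: the decorated witness.} Let $w$ be a lift of the loop of $c'$. We rewrite it by substituting, for $i=1,\dots,p$ in turn, each translate of $f_i$ by its expression in terms of $\vartheta_i$ and the other arcs of $\vartheta_i$. The result is a path
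\[\eta_0z_1\eta_1\cdots z_q\eta_q\]
in $\widetilde B$, where the $z_k$ are lifts of free arcs and the $\eta_k$ are made of lifts of translates of the $\vartheta_i^{\pm1}$. Each $z_k$ is joined to $w$ by a chain of at most $p$ such lifts, consecutive ones sharing an arc. By Lemma \ref{split}(2), any two anchors of the $z_k$ or of the ends of $w$ are joined by at most $2p+1$ links. By Step 1, we may assume that all these pairs are exact at $\Lambda$.

Now read each $z_k$ as its letter in $Z^\circ$. Suppose that $z_k$ and $z_{k+1}$ cancel in $b'$, so that they are inverse letters and the base letters of $\eta_k$ cancel out. The legal word between their anchors is then empty, so $\eta_k$ has trivial $\Lambda$-label by exactness. Deleting $z_k\eta_kz_{k+1}$ therefore changes neither $b'$, nor the $\Lambda$-label of $\beta$, nor the words between the remaining anchors.

Once no such cancellation is left, $\omega(b')$ is the concatenation of the letters $z_k$ and of the legal words between consecutive anchors. Windows contain no base letters. So by exactness, $\omega_\Lambda(b')$ is the reduced label of the last loop of $\beta$ in $Y'\vee Z^\circ$.

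\smallskip\noindent
\emph{Step 3: removing the decoration.} The graph $Y'\vee Z^\circ$ is folded. By Step 2 and \eqref{determined}, $\omega(b')$ is a concatenation of intervals of arcs of $Y'$, exactly as they appear in the words of $v'$, of letters of $Z^\circ$, and of inactive markers. Replace each copy by its original.

The new word is legal. Pairs of letters inside an arc occur in the words of $v$. In any other pair, each letter is unchanged or is a base letter replaced by a base letter with the same lines. So (L2) and (L3) persist, and (L1) holds because $Y^\circ$ is folded. Its base letters spell $b$, so the new word is $\omega(b)$.

The windows of $\omega(b)$ that contain no restored marker are the windows of $\omega(b')$. By \eqref{far}, the others lie inside the intervals of arcs. The same two statements hold for $v$ and $v'$. Hence the active letters of $\omega(b)$ are the letters of $Z^\circ$ and the edges of $Y^\circ$, as required. For the loops of $v$, the statement is Lemma \ref{split}(3).
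\end{proof}

\subsection{End of the proof of Proposition \ref{key}}
By induction, some pattern $X_1$ decides $\varphi$ at $(v,b)$. Take $\Lambda$ coarse enough for $X_1^\Lambda$ to be defined and for Lemma \ref{tame} to hold, and put $Y=X^{\Lambda_0}$. Let $B_2$ be the folding of $X_1^\Lambda\vee Y^\circ\vee Z^\circ$, with the images of the vertices of $Z^\circ$ distinguished. By Lemmas \ref{tame} and \ref{generic}, it suffices to show that the generic tuple of $\beta$ in $B_2$ satisfies $\varphi$.

Apply Lemma \ref{split} to $Y^\circ\to B_2$. We obtain $\widehat Y\in\M$ and a faithful subgraph $A_2$ of $B_2^\dagger$. The edges of $Z^\circ$ map to distinct free arcs with the same stabilizers, since their labels are distinct letters that do not occur in $v$. The loops of $Y^\circ$ are rewritten inside $A_2$. So $\beta$ has the same generic tuple in $B_2$ as in $A_2\vee Z^\circ$. Since $A_2$ folds by neutral moves, it has the same generic tuple in $D\vee Z^\circ$, where $D$ is the core of $\bar A_2$.

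We have immersions $Y^\circ\to D\to\widehat Y^\circ$, and $D$ is a union of lifts of arcs of $\widehat Y^\circ$. Replace each of these by the corresponding arc of $\widehat Y'$. This gives a folded graph $D'$ of finite type and immersions $Y'\to D'\to\widehat Y'$. Generic tuples do not depend on labels or on subdivision, so $\beta$ has the same generic tuple in $D'\vee Z$.

This last graph immerses in $\widehat Y'\vee Z$, so it is faithful by Lemma \ref{hopf}. Hence $\beta$ has the same generic tuple in its folding. The group of this folding contains that of $B^\Lambda$, and $\beta$ has labels $\omega_\Lambda(v',c')$ there. Since $B\geq X_0$ decides $\varphi$ at $(v',c')$, Lemma \ref{generic} shows that this generic tuple satisfies $\varphi$. Thus $\varphi(v,b)$ holds, which is the desired contradiction. \qed

\section{Proof of Theorem \ref{general}}\label{proofgeneral}

We show that $H_0=F(\Omega_0)\rtimes G$ is elementary in $H$ for every invariant subset $\Omega_0\subseteq\Omega$. Applying this to $\Omega_0=\emptyset$ and to an orbit of type $G/C$ gives $G\prec G[C]$.

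We use the Tarski--Vaught test. Suppose that $\varphi(a,c)$ holds in the standard group $H$, with $a$ in $H_0$. Let $s\in\Omega\setminus\Omega_0$ be a letter whose orbit occurs in $c$, and put $P=G_s$. For $m\in C_G(P)$, let $c(m)$ be obtained by substituting $m$ for the stable letter $s$. It suffices to find $m$ such that $\varphi(a,c(m))$ holds, since we can then eliminate the orbits outside $\Omega_0$ one at a time. By transfer, $m$ may be nonstandard.

Build the markers for this $P$. Take $m=m_n$ with $n$ infinite and $r\mid n+1$, and let $v=(a,c(m))$. By Proposition \ref{key}, some pattern decides $\varphi$ at $v$, and we may take its level $\Lambda$ as coarse as we like.

The entries of $v$ are finite products of $m^{\pm1}$ and standard elements. By \eqref{mult}, we may assume that $h\mapsto(\omega_\Lambda(h),g)$ respects all these products. We may also assume that no marker is active in the finite legal words of these standard elements. Since $n$ is infinite, some $\mu_j$ is active in $\omega(m)=\mu_1\cdots\mu_n$.

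Let $t$ be a new base letter with stabilizer $P$ and both lines equal to $U_j$. Replace each active letter with label $(gP,j)^{\pm1}$ by $gt^{\pm1}$. This decoration is compatible with the pattern, and it equals $(a,c(tm))$. The latter is the image of $(a,c)$ under the automorphism $s\mapsto tm$, $t\mapsto s$ of $H^*$. So it satisfies $\varphi$, and therefore so does $v$. \qed

\section{Systems of lines in Coxeter groups}

We now prove Theorem \ref{main}. Let $N\leq G\leq W$ and $C$ be as in the definition of an admissible subgroup. After conjugating, the infinite component of $\Pc(N)$ is $W_L$, and it is not affine. We may replace $N$ by a finite-index subgroup, so we assume that $N\leq W_L\cap W_0$, where $W_0$ is a torsion-free normal subgroup of finite index in $W$. We use the following known facts.
\begin{enumerate}[(i)]
\item The normalizer of $W_L$ is $W_L\times W_{L^\perp}$, and its centralizer is $W_{L^\perp}$ \cite[Lemma 2.1]{CM}. No other standard parabolic subgroup is conjugate to $W_L$ \cite[Section 3.1]{Kra}. Hence no conjugate of $W_L$ lies in $W_{L^\perp}$.
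\item There is $\gamma\in N$ all of whose non-trivial powers have parabolic closure $W_L$ \cite[Lemma 2.4, Corollary 2.17]{CM}.
\item Such an element has rank one in the Davis complex of $W_L$ \cite[Proposition 4.5]{CF}, so its axes are contracting \cite{BF}. Consequently $\gamma$ lies in a maximal virtually cyclic subgroup $E_0\leq W_L$, which preserves an axis $\ell$. The lines $g\ell$ with $g\in W_L\setminus E_0$ have uniformly bounded projections to $\ell$.
\item Some wall $M$ is transverse to $\ell$. The walls $M_i=\gamma^iM$ are disjoint, and the reflections in any two that are far enough apart have parabolic closure $W_L$ \cite[Lemmas 2.5 and 2.6, Corollary 2.12]{CM}.
\item Suppose that every wall of a long nested family meets every wall of another. Then the two families have affine parabolic closure, or the parabolic closures of the families obtained by discarding boundedly many walls at each end commute \cite[Lemma 2.8]{CM}.
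\end{enumerate}

Let $F_0$ be the finite pointwise stabilizer of $\ell$ in $E_0$. Replacing $\gamma$ by a power, we assume that it centralizes $F_0$. Put $E=E_0\times W_{L^\perp}$, where the second factor acts trivially on $\ell$. Let $\rho:W\to\ell$ be the projection onto the residue $W_L$, followed by the closest-point projection to $\ell$. This map is $E$-equivariant. Take one line $g\ell$ for each coset $gE$, and set
\[\pi_{g\ell}(h\ell)=g\rho(g^{-1}hE).\]
Fix a representative $g$ of each coset, and call the $gM_i$ the walls of the line $g\ell$. Each of them separates elements of $gE$.

In the Davis complex of $W_L$, the wall $M$ has bounded projection to $\ell$. Otherwise, by convexity and contraction, it would pass uniformly close to points of $\ell$ separated from it by arbitrarily many $M_i$. Also, an element of $W$ and its projection to $W_L$ are on the same side of each $M_i$. Hence $x\in W$ is on the same side of $M_i$ as $\rho(x)$, unless $M_i$ crosses $\ell$ within a uniformly bounded distance of $\rho(x)$.

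\begin{lemma}
These lines satisfy \textup{(P0)--(P4)} for $W$.
\end{lemma}

\begin{proof}
(P0) Suppose that $\rho(gE)$ has large diameter. Then many consecutive $M_i$ separate elements of $gE$. Their reflections lie in the parabolic subgroup $g(W_L\times W_{L^\perp})g^{-1}$, which therefore contains $W_L$ by (iv). By irreducibility and (i), $g$ normalizes $W_L$. Then (iii) gives $g\in E$.

(P1) Suppose that $d_Y(X,Z)$ and $d_X(Y,Z)$ are both large, and pick $x$ in the coset of $Z$. Many consecutive walls of $Y$ separate $x$ from the coset of $X$, and many consecutive walls of $X$ separate $x$ from the coset of $Y$. Take one wall from each family. The element $x$ and the two cosets occupy all four quadrants, so the two walls meet. By (iv) and (v), two conjugates of $W_L$ commute. This contradicts (i).

(P2) Fix elements in the cosets of $X$ and $Z$. Only finitely many walls separate them. If $d_Y(X,Z)$ is large, these include two walls of $Y$ that are far apart. By (P0), no other line has both of these among its walls.

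(P3) The element $\gamma$ centralizes the pointwise stabilizer $F_0\times W_{L^\perp}$ of $\ell$.

(P4) An element commuting with a non-trivial power of $\gamma$ normalizes $W_L$. So it lies in $E$ and acts on $\ell$ by a translation. If it also preserves another line, this translation is trivial by (P0). Thus the fixator of a set of lines is the centralizer of the corresponding conjugates of $\gamma$. Since $W$ is linear, chains of centralizers have bounded length.
\end{proof}

As $\gamma\in G$, the $G$-orbit of $\ell$ is a system of lines for $G$. The set $N\ell$ has at least two lines, because $N$ is not virtually cyclic. Its fixator in $W$ is $F_1\times W_{L^\perp}$, where $F_1\leq F_0$ is finite and normalized by $N$. So this fixator centralizes a finite-index subgroup of $N$. Conversely, an element centralizing a finite-index subgroup of $N$ fixes $N\ell$ pointwise, by the argument for (P4). Hence $C$ is the fixator of $N\ell$ in $G$, and Theorem \ref{main} follows from Theorem \ref{general}. \qed

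\section{Elementarily equivalent Coxeter groups}

\begin{proof}[Proof of Theorem \ref{reglue}]
By Theorem \ref{main}, it suffices to show that $W[C]\simeq W'[C]$; the computation extends the one in \cite[Section 9]{AP}. Let $g\in W$ and $g'\in W'$ induce $\alpha$ on $C$. Replacing $t$ by $t_1=tg$ presents $W[C]$ as the HNN extension of $W$ in which $t_1$ acts on $C$ by $\alpha$. Replacing $B$ by $t_1Bt_1^{-1}$ turns this into the same HNN extension of $W'$. Finally, $g'^{-1}t_1$ is a stable letter that centralizes $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
The groups $W,W'$ of \cite[Section 9]{AP} are amalgams of $A=S_3\times S_7\times S_4$ and $B=S_7\times S_4$ over $C=(\mathbb Z/2\mathbb Z)^5$. The two gluings differ by a permutation of the five generators of $C$. The normalizer $N_A(C)$ induces $\mathrm{Sym}\{2,3,4\}$ on these generators. The normalizer $N_B(C)$ induces
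\[\mathrm{Sym}\{1,2,4\}\times\mathrm{Sym}\{3,5\}\text{ in }W,\qquad \mathrm{Sym}\{2,4,5\}\times\mathrm{Sym}\{1,3\}\text{ in }W'.\]
In both groups, every permutation is therefore induced by a conjugation.

In each of them, $N=N_A(C)\ast_CN_B(C)$ is not virtually abelian. Its parabolic closure has only one infinite component, since the ambient group is virtually free. An element centralizing a finite-index subgroup of $N$ commutes with two hyperbolic elements of $N$ having distinct axes in the Bass--Serre tree. So it fixes these axes and lies in $C$. Conversely, the finite normal subgroup $C$ centralizes a finite-index subgroup of $N$. Thus $C$ is admissible, and $W\equiv W'$.

Now let $\widehat W$ be the graph product over a pentagon with consecutive vertex groups $W,\langle x_1\rangle,\dots,\langle x_4\rangle$, where the $x_i$ are involutions. Define $\widehat W'$ and $\widehat A$ in the same way. The Coxeter groups $\widehat W$ and $\widehat W'$ are irreducible. They are one-ended, because no spherical subset separates the nerve \cite[Theorem 8.7.2]{Dav}.

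Put $D=\langle x_1,x_4\rangle\simeq D_\infty$. Both groups are amalgams of $\widehat A$ and $B\times D$ over $C\times D$. The centralizer of a non-trivial element of $W$ lies in $W\times D$, and likewise for $W'$. So the same subgroup $N$ shows that $C\times D$ is admissible. Theorem \ref{reglue} gives $\widehat W\equiv\widehat W'$.

A finite subgroup of maximal order in $\widehat W$ is conjugate to $A\times\langle x_1\rangle$ or to $A\times\langle x_4\rangle$. Its centre has order two, and the centralizer of this centre, modulo the centre, is $W\ast\mathbb Z/2\mathbb Z$. Since $W$ and $W'$ are freely indecomposable and not isomorphic, $\widehat W\not\simeq\widehat W'$.
\end{proof}

\section{Right-angled Artin groups}

In this section graphs are finite simplicial graphs, and $C(\cdot)$ denotes a centralizer in $A_\Gamma$. We recall the description of centralizers \cite{Ser}. A non-trivial element is conjugate to a product of \emph{pure factors}, whose supports are the irreducible components of a set $L$. Its centralizer is then the direct product of $A_{L^\perp}$ and of the maximal cyclic subgroups containing these factors. The centralizer of any subset is conjugate to the direct product of a free abelian group and a subgroup $A_Y$ \cite{DKR}.

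If $L$ is irreducible and $|L|\geq2$, then every subgroup of $A_L$ that is of finite index, or non-trivial and normal, contains two non-commuting elements with support $L$. So its centralizer is $A_{L^\perp}$.

\subsection{Deleting a redundant vertex}
Let $v$ be redundant, with $\lk(v)=L^\perp$, and put $G=A_{\Gamma\setminus v}$. Then $A_\Gamma=G[A_{L^\perp}]$. Embed $G$ in the graph product of infinite dihedral groups $\langle x^+,x^-\rangle$ by $x\mapsto x^+x^-$. This graph product is a Coxeter group. The parabolic closure of $N=A_L$ is generated by the $x^\pm$ with $x\in L$, and it is irreducible. So $A_{L^\perp}$ is admissible in $G$, and $G\prec A_\Gamma$ by Theorem \ref{main}.

To prove Theorem \ref{raag}, it remains to show that a graph without redundant vertices is determined by the theory of its group.

\subsection{Blocks}
For an irreducible set $L$, put $B(L)=\{w:\lk(w)\supseteq L^\perp\}$. This set is irreducible, contains $L$, and satisfies $B(L)^\perp=L^\perp$. We call it a \emph{block}. Two blocks are \emph{orthogonal} if $B\subseteq B'^\perp$. A vertex $v$ is \emph{strong} if $B(v)=\{v\}$, and a block is \emph{large} if it has at least two vertices.

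\begin{lemma}\label{blocks}
A graph without redundant vertices is determined by its set of blocks, with inclusion, orthogonality and largeness.
\end{lemma}

\begin{proof}
Two vertices $v,w$ are adjacent if and only if $B(v)$ and $B(w)$ are orthogonal. So it suffices to find the size of $T=\{v:B(v)=B\}$ for each large block $B$. The set $D=B\setminus T$ is the union of the blocks properly contained in $B$. The vertices of $T$ have link $B^\perp$, and they are adjacent to no vertex of $B$.

Since no vertex is redundant, there are three cases. If $D$ is empty, then $|T|=2$. If $D$ is irreducible and $D^\perp=B^\perp$, then $|D|\geq2$ and $|T|=0$. Otherwise $T$ is non-empty, and $|T|=1$.

These cases can be read from the blocks. The set $D$ is irreducible if and only if the proper sub-blocks do not split into two orthogonal families. We have $D^\perp=B^\perp$ if and only if every block orthogonal to all proper sub-blocks is orthogonal to $B$.
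\end{proof}

Let $\bar B$ be the set of vertices commuting with all of $B^\perp$. Then $A_{\bar B}=C(A_{B^\perp})$ is the product of $A_B$ and the centre of $A_{B^\perp}$. Distinct blocks $B,B'$ are orthogonal if and only if $\bar B$ and $\bar B'$ commute. If $B'$ is large, then $B\subseteq B'$ if and only if $\bar B\subseteq\bar B'$ and these two sets do not commute.

\subsection{Recovering the blocks from the theory}
We define two families of subgroups by first-order conditions. We quantify over centralizers of at most $n$ elements, where $n$ bounds the number of vertices in both graphs under consideration.

The \emph{first family} consists of the non-abelian centralizers $M$ with two properties. First, $M$ is the double centralizer of its set of commutators. Second, no non-central element of $M$ commutes with all $M$-conjugates of a non-central element. The second property says that $M$ is conjugate to the product of an abelian group and a single $A_L$, with $L$ irreducible and $|L|\geq2$. The first then says that $M$ is conjugate to $C(A_{L^\perp})$. So this family consists of the conjugates of the groups $A_{\bar B}$ with $B$ large.

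Call $h$ \emph{weak} if it is a non-central element of some $M$ in the first family such that, for every $z$ in the centre of $M$, the group $C(M)$ is normal in $C(hz)$ and the quotient is abelian with exactly two classes modulo squares.

A pure factor whose support $L$ is not a single strong vertex is weak: take $M=A_{\overline{B(L)}}$. Conversely, let $h=h_0z_0$ be weak for $M=A_{\bar B}$, with $h_0\in A_B$ and $z_0$ central in $M$. Taking $z=z_0^{-1}$ shows that $h_0$ is a pure factor whose support $L$ satisfies $L^\perp=B^\perp$. So $L$ is not a single strong vertex. Thus every weak element has a pure factor of this kind.

The \emph{second family} consists of the centres of the groups $C(g)$, for $g\neq1$, that contain no weak element. Let $L$ be a non-empty clique of strong vertices. Let $X(L)$ consist of $L$ and of the vertices of $L^\perp$ that commute with all of $L^\perp$. A vertex $w$ of the latter kind is strong: any other vertex of $B(w)$ would lie in $L^\perp$, hence in $\lk(w)$, which is impossible. It follows that the second family consists of the conjugates of the groups $A_{X(L)}$. For a strong vertex $v$ we have $X(v)=\overline{\{v\}}$, and $X(v)\subseteq X(L)$ whenever $v\in X(L)$.

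Both families have finitely many conjugacy classes. By abelianization, $A_X$ is conjugate into $A_Y$ if and only if $X\subseteq Y$. By retracting onto pairs of generators, $A_X$ and $A_Y$ have commuting conjugates if and only if $X$ and $Y$ commute. The rank of a free abelian group is read from the index of its subgroup of squares. So the theory determines the sets $\bar B$ for $B$ large and the sets $X(L)$, as a finite structure with inclusion, commutation and the numbers $|X(L)|$.

Let $\nu(X)$ be the number of strong vertices $v$ with $X(v)=X$. Then
\[|X(L)|=\sum_{X\subseteq X(L)}\nu(X),\]
where $X$ ranges over the sets of the second family. So the numbers $\nu(X)$ are determined as well. Hence the theory determines the set of all blocks, with inclusion, orthogonality and largeness. Lemma \ref{blocks} completes the proof of Theorem \ref{raag}. \qed

\end{document}
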